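\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem*{theorema}{Main Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Pb}{\mathbf P}
\newcommand{\Ex}{\mathbf E}
\newcommand{\Cr}{\mathcal C}
\newcommand{\G}{\mathcal G}
\newcommand{\F}{\mathcal F}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\area}{area}

\begin{document}
\title{Most rational maps of large degree are chaotic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the space of rational maps of degree $d$ on the Riemann
sphere, with its Fubini--Study probability measure. By theorems of Rees
and Aspenberg, the Collet--Eckmann maps whose Julia set is the whole
sphere form a set of positive measure. We prove that the measure of this
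set tends to one as $d$ tends to infinity, and that its complement has
measure $d^{-1+o(1)}$. The proof is a parameter exclusion which starts
from the whole space of maps, following an idea used by Takahasi for
circle maps with large slopes.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
A basic question in holomorphic dynamics is: {\it how does a typical
rational map of degree $d$ behave?} If ``typical'' is meant
topologically, the expected answer is that the map is hyperbolic
\cite{Mc}. If it is meant in the sense of measure, chaotic maps must be
taken into account. Rees \cite{Re} proved that the maps which are ergodic
with respect to area, and have the whole sphere as their Julia set, form
a set of positive Lebesgue measure. This is the complex counterpart of
Jakobson's theorem \cite{Ja}. Aspenberg \cite{As1} proved that
Collet--Eckmann maps have positive measure. Astorg, Gauthier, Mihalache
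and Vigny \cite{AGMV} found positive measure sets of such maps near every
point in the support of the bifurcation measure, and Aspenberg \cite{As2}
showed that the slowly recurrent ones with empty Fatou set are density
points.

All these results are local. They start from a map already known to be
chaotic and work in a neighborhood of unspecified size. They leave open
whether chaotic maps take up a minute part of the space or nearly all of
it. To our knowledge, no positive lower bound on their measure that is
independent of $d$ has been available. We show that for large $d$ they
take up nearly all of it.

The space of rational maps of degree $d$ is an open subset of
$\C\mathbb P^{2d+1}$. We give it the normalized Fubini--Study volume
$\Pb$ of the rotation invariant Hermitian product. This is the law of
\[
f=\frac PQ,\qquad
P(z)=\sum_{k=0}^d\xi_k\binom dk^{1/2}z^k,\qquad
Q(z)=\sum_{k=0}^d\xi'_k\binom dk^{1/2}z^k,
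\]
where the $\xi_k,\xi_k'$ are independent standard complex Gaussians. It
is equivalent to Lebesgue measure, and it is invariant under composing
$f$ with a rotation on either side. Ancona \cite{An} studied the
distribution of the critical points in this model.

Our starting point is the work of Takahasi \cite{Ta} on the circle maps
$\theta\mapsto\theta+a+L\Phi(\theta)$. His observation is that for large
$L$ the exclusion of parameters need not begin near a good map. It can
begin with all parameters, if the first $N$ steps are treated separately.
A rational map of large degree has derivative of order $\sqrt d$ at most
points, so the degree can play the part of $L$. There is, however, a new
difficulty. In \cite{Ta} the number of critical points is fixed, and one
can require all critical orbits to start in the expanding region. Here
there are $2d-2$ critical values, while the region in which $f$ contracts
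has area of order $1/d$. So we have to allow critical orbits to enter
that region from the first iterate on.

\subsection{Statement of the result}
We use the chordal distance $\sigma$, normalized so that the sphere has
diameter one. A disc $B(z,r)$ then has normalized area $r^2$. We write
$|Df|$ for the norm of the derivative in this metric and $\Cr$ for the
set of critical points of $f$.

\begin{theorema}
For every $\varepsilon>0$ there exist $\lambda>0$ and $A_1>0$ such that
the following holds for all sufficiently large $d$. With probability at
least $1-d^{-1+\varepsilon}$, the Julia set of $f$ is the whole sphere
and
\begin{equation}\label{CE}
|Df^n(f(c))|\geq d^{\lambda n-A_1}\quad
\text{for every $c\in\Cr$ and every $n\geq0$.}
\end{equation}
On the other hand, $f$ has an attracting fixed point with probability at
least $d^{-1}(\log d)^{-K}$, where $K$ is an absolute constant.
\end{theorema}

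In particular the probability that the Fatou set is non-empty is
$d^{-1+o(1)}$, and the measure of the set of hyperbolic maps tends to
zero. Condition \eqref{CE} is the Collet--Eckmann condition. By
\cite[Theorems B and C]{PRL}, a Collet--Eckmann map with empty Fatou set
has a unique invariant probability that is absolutely continuous with
respect to area. This measure is exponentially mixing and satisfies the
central limit theorem. So all this holds with probability
$1-d^{-1+o(1)}$. We do not decide whether the exceptional probability has
the exact order $1/d$.

\subsection{Outline of a proof}
As in \cite{Ta}, the induction has two parts. The first part concerns the
first $N$ iterates of the critical points, where $N$ is large but
independent of $d$. We reveal the Gaussian polynomials along a critical
orbit, and show that the orbit passes near $\Cr$ at most $M$ times, with
$M$ independent of $N$. This bounds the degree of pull-backs of small
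discs. An argument in the manner of Przytycki and Rohde \cite{PR} then
gives expansion outside a small neighborhood of $\Cr$.

The second part concerns all later iterates and takes place on the
complex lines $\{f+t\colon t\in\C\}$. It descends from Benedicks and
Carleson \cite{BC} and Tsujii \cite{Ts}. The inductive assumption is
Tsujii's bound on the total depth of the returns to $\Cr$. As in
\cite{Ta}, we show that essential returns carry half of the total depth,
and estimate the excluded set by a hierarchy of coverings. We define
essential returns by univalent pull-backs and control the others by
Przytycki's shrinking neighborhoods \cite{Pr}. No decomposition into
bound and free periods is then needed.

Section 2 contains three lemmas on a single iterate. Section 3 treats the
first $N$ steps. Sections 4 and 5 are deterministic, and derive the
growth of derivatives from the inductive assumption. Section 6 estimates
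the parameters excluded after step $N$. Section 7 proves the lower bound.

Fix $\varepsilon\in(0,1)$. All constants are chosen in terms of
$\varepsilon$, and $d$ is then taken large. The letter $K$ denotes
positive constants independent of $d$, which may change from line to
line. We write $X\lesssim Y$ for $X\leq(\log d)^KY$, and put
\[
\Lambda=(\log d)^2,\quad \theta=\tfrac1{100},\quad
r_0=d^{-\frac12-\theta},\quad r_1=d^{-\frac12-2\theta},\quad H_0=400.
\]

\section{Basic lemmas}
Regard $F=(P,Q)$ as a homogeneous map of $\C^2$. Given a point $z$ of the
sphere, choose $g\in SU(2)$ whose rotation takes $0$ to $z$, and write
\[
F_z(u)=F\bigl(g(u/\sqrt d,1)\bigr)=\sum_k a_ku^k,\qquad a_k=a_k(z)\in\C^2.
\]
We call $u$ the {\it scaled coordinate} at $z$. The point with coordinate
$u$ lies at distance $|u|/\sqrt{d+|u|^2}$ from $z$, and its image under
$f$ is $[F_z(u)]$. For fixed $z$, the $a_k$ are independent centered
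Gaussian vectors with covariance $v_kI$, where
$v_k=\binom dkd^{-k}\to1/k!$ and $v_0=v_1=1$.

After rotating the target so that $f(z)=0$, we write $F_z=(p,q)$ and
$p=\sum_{k\geq1}p_ku^k$. Then $|q(0)|=|a_0|$ and
$|p_k|=|a_0\wedge a_k|/|a_0|$. Given $a_0$, the $p_k$ are independent
Gaussians with variances $v_k$. The critical points are the zeros of
\[
w_z=F_z\wedge F_z'=a_0\wedge a_1+2(a_0\wedge a_2)u+\cdots,
\]
and $|Df(z)|=\sqrt d\,|p_1|/|a_0|=\sqrt d\,|w_z(0)|/|a_0|^2$.

Let $\G$ be the event that $|F|\leq\log d$ on the unit sphere of $\C^2$.
Then
\begin{equation}\label{G}
\Pb(\G)\geq1-d^{-10}.
\end{equation}
Indeed, for a homogeneous polynomial of degree $n$, the supremum of the
squared modulus on the unit sphere is at most $n+1$ times its mean. Hence
$\Ex\sup|P|^{2m}\leq(md+1)m!$, and likewise for $Q$. Markov's inequality
with $m=\lceil\log d\rceil$ gives \eqref{G}.

On $\G$ we have $|F_z(u)|\leq e^{|u|^2/2}\log d$. Cauchy's estimates give
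$\sum_k3^k|a_k(z)|\leq\Lambda$ for every $z$. In particular, on $\G$,
\begin{equation}\label{near}
\dist(z,\Cr)\leq r\leq d^{-1/2}\quad\text{implies}\quad
|w_z(0)|\lesssim\sqrt d\,r .
\end{equation}

\subsection{Non-degeneracy}
Let $\G_1$ be the event that $\G$ holds and that
$|a_0\wedge a_1|+|a_0\wedge a_2|\geq d^{-8}$ at every point.

\begin{lemma}\label{nondeg}
We have $\Pb(\G_1)\geq1-Kd^{-4}$. On $\G_1$ we have $|a_0|\geq d^{-9}$
everywhere, and
\begin{itemize}
\item[(F1)] the critical points are simple, their mutual distances are at
least $d^{-10}$, and $d^{-20}\dist(z,\Cr)\leq|Df(z)|\leq d^{10}$ for all
$z$.
\end{itemize}
\end{lemma}

\begin{proof}
On $\G$, Bernstein's inequality along one-parameter subgroups of $SU(2)$
shows that $a_0,a_1,a_2$ are Lipschitz in $g$ with constant
$\lesssim d$. So if $|a_0\wedge a_1|+|a_0\wedge a_2|<d^{-8}$ somewhere,
the sum is less than $2d^{-8}$ on a disc of area $d^{-20}$. At a fixed
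point the latter has probability at most
\[
K\,\Ex\min\{1,d^{-32}|a_0|^{-4}\}\leq Kd^{-24}\,\Ex|a_0|^{-3}\leq Kd^{-24}.
\]
Fubini's theorem and Markov's inequality give the first assertion.

On $\G_1$ we have $|a_0|\geq d^{-8}/\Lambda$, which gives the bounds on
$|a_0|$ and $\sup|Df|$. If $|w_z(0)|\leq d^{-20}$, then
$|w_z'(0)|\geq d^{-8}$. By Rouch\'e's theorem $w_z$ has exactly one zero
in $|u|<d^{-9}$, and this zero has modulus at most $2d^8|w_z(0)|$. Since
$|Df(z)|\geq|w_z(0)|$ for every $z$, the rest of (F1) follows.
\end{proof}

\subsection{Pull-backs by one iterate}
\begin{lemma}\label{onestep}
Outside an event of probability $\lesssim d^{-1}$ the following holds.
\begin{itemize}
\item[(F2)] For every $z$, the component of $f^{-1}(B(f(z),r_0))$
containing $z$ is simply connected, has diameter at most $r_1$, and is
mapped by $f$ with degree at most $H_0$.
\end{itemize}
\end{lemma}

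\begin{proof}
Assume $\G_1$, and put $x=x(z)=\min\{d^{-3\theta},|a_0(z)|/(4\Lambda)\}$.
For $|u|\leq x$ we have $|F_z(u)-a_0|\leq|a_0|/4$, so $q$ does not vanish
there. We claim that, outside an event of probability $\lesssim d^{-1}$,
\begin{equation}\label{osc}
\max_{|u|\leq x(z)}|p/q|\geq d^{-1/2}\quad\text{for every }z.
\end{equation}
Suppose this fails at $z$, and let $z'$ have scaled coordinate
$|u|\leq x(z)/4$. The values of $|a_0|$, and of $x$, at $z$ and $z'$
agree up to a factor $2$. In the coordinates attached to $z'$ we have
$|p/q|\leq3d^{-1/2}$ for $|u|\leq x(z')/4$. Hence at $z'$
\[
|a_0|\geq d^{-9},\qquad |p_k|\leq Kd^{-1/2}|a_0|x^{-k}\quad(k=1,2,3).
\]
The integral of $d\,x^{-2}$ over the set of points satisfying these
inequalities is therefore at least $K^{-1}$. Its expectation is at most
\[
Kd\;\Ex\Bigl[1_{|a_0|\geq d^{-9}}\,x^{-2}\prod_{k=1}^3
\min\{1,d^{-1}|a_0|^2x^{-2k}\}\Bigr].
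\]
Where $x=|a_0|/(4\Lambda)$, the factors $k=1,2$ give a contribution
$\lesssim d^{-1}\Ex[1_{|a_0|\geq d^{-9}}|a_0|^{-4}]\lesssim d^{-1}$.
Where $x=d^{-3\theta}$, the three factors give at most
$Kd^{-2+42\theta}$. This proves the claim.

Assume \eqref{osc}, and let $T$ be the Taylor polynomial of $p$ of degree
$H_0$. On $|u|\leq x$ we have $|p-T|\leq\Lambda d^{-12}$. So
$\max_{|u|\leq x}|T|\geq\frac12|a_0|d^{-1/2}$. Choose $s\in[x/2,x]$ at
distance at least $x/(4H_0+4)$ from the moduli of all zeros of $T$.
Factoring $T$, we get $|T|\geq K^{-1}|a_0|d^{-1/2}$ on the circle $|u|=s$.
Thus $|T|>|p-T|+2r_0|q|$ on this circle.

It follows that the component in (F2) lies inside the circle, so its
diameter is at most $2x/\sqrt d\leq r_1$. It is simply connected by the
maximum principle. By Rouch\'e's theorem, $p/q$ takes each value of
modulus at most $2r_0$ at most $H_0$ times inside the circle.
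\end{proof}

\subsection{Conditioning}
Put $\varrho(z,y)=\min\{1,\sqrt d\,\sigma(z,y)\}$.

\begin{lemma}\label{cond}
Let $y_1,\dots,y_m$ be a list of points in which no point occurs more
than twice. Condition $F$ on all $a_0(y_i)$, and also on $a_1(y_i)$ when
$y_i$ occurs twice. Let $z$ be another point and
$s=\prod_i\varrho(z,y_i)$. With $K$ depending only on $m$:
\begin{itemize}
\item[(a)] for every $y$, the probability that $\sigma(f(z),y)\leq r$ and
$|a_0(z)|\leq\Lambda$ is at most $K\Lambda^2r^2/s^2$;
\item[(b)] given also $a_0(z)$, the probability that $p_1(z)$ lies in a
prescribed disc of radius $r$ is at most $Kr^2/s^2$;
\item[(c)] the probability that $|w_z(0)|\leq r$ is at most $Kr/s^2$.
\end{itemize}
The same holds if the points are chosen successively as functions of the
data already revealed.
\end{lemma}

\begin{proof}
After the conditioning, $P$ and $Q$ are equal to their means plus
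independent standard Gaussian elements of the space of polynomials
vanishing at the $y_i$, with multiplicity. By induction on the number of
conditions, this remains true for successively chosen points.

Let $u_i$ be the scaled coordinate of $y_i$ at $z$, so that
$|u_i|\geq\varrho(z,y_i)$. The polynomials $h(u)=\prod_i(1-u/u_i)$ and
$uh(u)$ belong to that space. Their norms are at most $K/s$, because the
squared norm of $\sum h_ku^k$ is $\sum|h_k|^2/v_k$. Hence every unit
linear form of $a_0(z)$ is Gaussian with standard deviation at least
$s/K$. Given $a_0(z)$, the same is true of $a_1(z)$. This proves (b).

In (a), a unit linear form vanishing on the line over $y$ has modulus at
most $\Lambda r$ at $a_0(z)$. In (c), either $|a_0|\leq\sqrt r$ or
$|p_1|\leq\sqrt r$. Both estimates follow.
\end{proof}

\section{Parameter exclusion: the first steps}
Put $f_t=f+t$. All these maps have the same critical points. For
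$c\in\Cr$ write $z_j=f^j(c)$. Let $X$ be the vector field
$\partial/\partial z$, whose norm at $y$ is $\sigma(y,\infty)^2\leq1$. If
$z_1,\dots,z_{n-1}\notin\Cr$, then
\begin{equation}\label{tau}
\frac{d}{dt}f_t^n(c)\Big|_{t=0}=Df^{n-1}(z_1)\,\tau_n,\qquad
\tau_n=\sum_{j=1}^n\bigl(Df^{j-1}(z_1)\bigr)^{-1}X(z_j).
\end{equation}
Given $A$, $M$ and $N$, we call $f$ {\it admissible} if it satisfies
(F1), (F2) and, for every $c\in\Cr$:
\begin{itemize}
\item[(F3)] $\dist(z_j,\Cr)\geq d^{-A}$ for $1\leq j\leq N$, and
$\dist(z_j,\Cr)\leq r_1$ for at most $M$ of these $j$;
\item[(F4)] $|\tau_N|\geq d^{-A}$.
\end{itemize}

\begin{prop}\label{initial}
There exist $A\geq20$ and $M$, depending only on $\varepsilon$, such that
for every fixed $N\geq2$ the probability that $f$ is not admissible is
$\lesssim d^{-1+2\varepsilon}$.
\end{prop}

The point is that $A$ and $M$ do not depend on $N$.

\subsection{Reduction to one critical point}
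For a point $z$, let $\Pb_z^0$ be the law of $F$ obtained by replacing
$a_1(z)$ by its orthogonal projection to $\C a_0(z)$. Let $\Pb_z^*$ have
density $|p_2(z)|^2/v_2$ with respect to $\Pb_z^0$. We use the Kac--Rice
formula \cite{AW}, which here is the coarea formula on the variety of
pairs $(F,c)$. For non-negative Borel functions $\Psi$ it reads
\[
\Ex\sum_{c\in\Cr}\Psi(F,c)=(2d-2)\int\Ex_z^*\Psi(F,z)\,d\area(z).
\]
Indeed, given $a_0$, the density of $w_z(0)$ at zero is
$1/(\pi|a_0|^2)$, and the Jacobian is $|w_z'(0)|^2=4|a_0|^2|p_2|^2$. The
constant is determined by $\Psi=1$.

By Lemmas \ref{nondeg} and \ref{onestep}, it suffices to prove the
following uniformly in $z$. Under $\Pb_z^*$, the probability that $\G_1$
holds and (F3) or (F4) fails for $c=z$ is $\lesssim d^{-2+2\varepsilon}$.
Conjugating by a rotation, we assume $z=z_0=0$ and drop the subscript.
This only moves the zero of $X$ to another fixed point of the sphere.

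In the rest of this section all events are intersected with $\G_1$. There
$\Pb^*\lesssim\Pb^0$, so we may compute with $\Pb^0$ when convenient.
Lemma \ref{cond} applies to $\Pb^0$ once $a_0(0)$ and $a_1(0)$ are
revealed. Inside a chain of conditional probabilities we retain from
$\G_1$ only consequences that depend on revealed data, such as
$|a_0(z_j)|\leq\Lambda$.

\subsection{Recurrence of a critical orbit}
For $j\geq1$ put
\[
\rho_j=\min_{0\leq i<j}\varrho(z_j,z_i),\qquad
s_j=\varrho(z_j,z_0)^2\prod_{0<i<j}\varrho(z_j,z_i).
\]
Call the time $j$ {\it old} if $\rho_j<1$, and {\it new} otherwise. Time
$0$ is new, and we put $s_0=1$. Thus $s_j=1$ at all new times. A {\it
run} is a maximal interval of old times in $[1,N]$.

Let $\F_j$ be generated by $a_1(0)$ and $a_0(z_0),\dots,a_0(z_{j-1})$,
with $\F_0$ trivial. The point $z_j$ is $\F_j$-measurable, and $z_1$ is
uniformly distributed. By Lemma \ref{cond}(a), for $0\leq j<N$ and
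$x\leq1$,
\begin{equation}\label{step}
\Pb^0(\rho_{j+1}<x\mid\F_j)\lesssim\frac{x^2}{d\,s_j^2}.
\end{equation}

\begin{lemma}\label{old}
Let $L=\lceil1/\varepsilon\rceil+1$. The $\Pb^*$-probability that $[1,N]$
contains more than $L$ old times is $\lesssim d^{-2+2\varepsilon}$.
\end{lemma}

\begin{proof}
Each run begins just after a new time. By \eqref{step}, the probability
of two or more runs is $\lesssim d^{-2}$. So it suffices to bound the
probability that the first run has more than $L\geq3$ elements.

Fix its first element $k$. The event $\rho_k<d^{-1/2}$ has probability
$\lesssim d^{-2}$. We may therefore fix one of $O(\log d)$ dyadic numbers
$x\in[d^{-1/2},1]$ and assume $x/2\leq\rho_k<x$. Given $\F_{k-1}$, this
has probability $\lesssim x^2/d$. The points $z_0,\dots,z_{k-1}$ are
$d^{-1/2}$-separated, so any point has $\varrho$-distance less than $1/2$
from at most one of them. We distinguish four cases.

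\smallskip
{\it Case} (i): $\varrho(z_k,0)\geq1/8$. Then $s_k\geq x/K$. So $k+1$ is
old with conditional probability $\lesssim d^{-1}x^{-2}$, and the total
is $\lesssim d^{-2}$.

\smallskip
In the remaining cases $\rho_k=\varrho(z_k,0)<1/8$, and
$s_k\geq x^2/K$.

\smallskip
{\it Case} (ii): $k\geq2$ and $\varrho(z_{k+1},0)\geq1/2$. Then
$\varrho(z_{k+1},z_k)\geq3/8$, so $s_{k+1}\geq\rho_{k+1}/K$. Condition on
$\F_k$. For dyadic $y\in[d^{-1/2},1]$, the probability that
$y/2\leq\rho_{k+1}<y$ and that $k+2$ is old is
\[
\lesssim\frac{y^2}{dx^4}\cdot\frac1{dy^2}=d^{-2}x^{-4}.
\]
The event $\rho_{k+1}<d^{-1/2}$ obeys the same bound. The total is
$\lesssim d^{-3}x^{-2}\leq d^{-2}$.

\smallskip
{\it Case} (iii): $k\geq2$ and $\varrho(z_{k+1},0)<1/2$. Let
$u=\sqrt d\,z_k$, so that $|u|\leq2x$. The assumption gives
$|P(z_k)|\leq\Lambda d^{-1/2}$. At the point $0$ we have $a_1=\mu a_0$
with $|\mu|\leq\Lambda/|a_0|$, and therefore
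\[
|P(z_k)-P(0)(1+\mu u)|\leq4\Lambda x^2 .
\]
If $|\mu u|\geq1/2$, then $|a_0(0)|\lesssim x$. Otherwise
$|P(0)|\lesssim x^2+d^{-1/2}$. The union of these two events belongs to
$\F_1\subset\F_{k-1}$ and has probability $\lesssim x^4+d^{-1}$. By
\eqref{step} at times $k-1$ and $k$, the total is
\[
\lesssim(x^4+d^{-1})\cdot\frac{x^2}d\cdot\min\{1,d^{-1}x^{-4}\}\leq2d^{-2}.
\]

\smallskip
{\it Case} (iv): $k=1$. Here we work with $\Pb^*$. Normalize $F_0=(p,q)$
using the rotation $y\mapsto(y+z_1)/(1-\bar z_1y)$ of the target. Since
$\Pb^*$ is invariant under unitary maps of the target, $z_1$ is uniform
and independent of $(p,q)$. Put $u_j=\sqrt d\,z_j$ and
$\psi=\sqrt d\,p/q$. The density of $u_1$ is at most $1/d$, we have
$|u_1|\geq d^{-1/2}/2$, and
\begin{equation}\label{rec}
u_{j+1}=\frac{\psi(u_j)+u_1}{1-\bar u_1\psi(u_j)/d}.
\end{equation}
Let $b=\sqrt d\,p_2/q(0)$ and
$x_*=\min\{1,|p_2|,|a_0|\}/(100\Lambda)$. Since $p_1=0$, on $\G$ we have
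\begin{equation}\label{quad}
|\psi'(u)-2bu|\leq|bu|/5\quad\text{for }|u|\leq2x_* .
\end{equation}
The probability that $|bu_1|\leq d^\varepsilon$ is at most
$Kd^{-1+2\varepsilon}\Ex^*|b|^{-2}\leq Kd^{-2+2\varepsilon}$. So assume
$|bu_1|>d^\varepsilon$.

As the times $1,\dots,L+1$ are old, we have $|u_j|\leq2j$ for
$j\leq L+1$. Hence $|\psi(u_j)|\leq K$ for $j\leq L$. By \eqref{rec} and
\eqref{quad}, $|u_1|\leq|u_j|\leq x_*$ implies
$|u_{j+1}|\geq\frac12d^\varepsilon|u_j|$. So there is a first $j\leq L$
with $|u_j|>x_*$. For this $j$, the point $u_j$ belongs to
\[
Y=\{u\colon x_*<|u|\leq2L,\ |\psi(u)|\leq K\}.
\]

The set $Y$ depends only on $(p,q)$. On $\G$, the relation $u\in Y$
forces $|p(u)|\lesssim d^{-1/2}$. Given $a_0,a_1,a_2$, the variable
$p(u)$ is Gaussian with variance at least $v_3|u|^6$. Since
$\Pb^*(x_*\leq y)\lesssim y^4$, the planar measure of $Y$ satisfies
\begin{equation}\label{Y}
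\Ex^*[1_\G|Y|]\lesssim\Ex^*\min\{1,d^{-1}x_*^{-4}\}\lesssim d^{-1}.
\end{equation}

Now fix $(p,q)$. Cover the annulus $d^{-1/2}/2\leq|u|\leq x_*$ by
$O(\log d)$ discs $|u-u_*|\leq|u_*|/100$ centered in it. Sort the values
of $u_1$ under consideration according to $j$ and to the discs containing
$u_1,\dots,u_{j-1}$. There are $\lesssim1$ classes. For $u_1,u_1'$ in the
same class and $i<j$, \eqref{quad} gives
$|\psi(u_i)-\psi(u_i')|\geq d^\varepsilon|u_i-u_i'|$. By \eqref{rec},
\[
|u_{i+1}-u'_{i+1}|\geq\tfrac12d^\varepsilon|u_i-u_i'|-2|u_1-u_1'| .
\]
Induction gives $|u_j-u_j'|\geq|u_1-u_1'|$. So each class has measure at
most $|Y|$. By \eqref{Y} and the bound on the density of $u_1$, the total
probability is $\lesssim d^{-2}$.
\end{proof}

\subsection{Proof of Proposition \ref{initial}}
By Lemma \ref{old} we may assume that there are at most $L$ old times.

We first bound $s_j$ from below. Put $\beta_0=0$ and
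$\beta_{i+1}=(L+2)(\beta_i+2)+1$. If $s_j\geq d^{-\beta_i}$, then by
\eqref{step} we have $\rho_{j+1}\geq d^{-\beta_i-2}$ outside an event of
probability $\lesssim d^{-5}$. At most $L+2$ factors of $s_{j+1}$ are
less than $1/2$: at most $L$ come from old times and at most two from a
new time. So $s_{j+1}\geq d^{-\beta_{i+1}}$. Since $s_j=1$ at new times,
we may assume
\[
s_j\geq d^{-\beta}\quad\text{for all }j\leq N,\qquad\text{where }\beta=\beta_L .
\]
Set $A=2\beta(L+1)+20$ and $M=L+150$.

To prove (F3), reveal both $a_0$ and $a_1$ successively along the orbit.
At $z_j$, the number $s$ in Lemma \ref{cond} is then at least $s_j^2$. By
\eqref{near} and Lemma \ref{cond}(c), $\dist(z_j,\Cr)\leq r$ implies an
event of conditional probability $\lesssim\sqrt d\,r\,s_j^{-4}$. For
$r=d^{-A}$ this is $\lesssim d^{-3}$. For $r=r_1$ and new $j$ it is
$\lesssim d^{-2\theta}$, so the probability of $150$ such new times is
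$\lesssim d^{-3}$. This proves (F3).

To prove (F4), reveal $\F_{N+1}$ and then $a_1(z_2),\dots,a_1(z_N)$. We
have
\[
\tau_N=X(z_1)+Df(z_1)^{-1}\tau',
\]
where $\tau'$ is now known. Outside an event of probability $d^{-4}$ we
have $|X(z_1)|\geq d^{-4}$. If $|\tau_N|<d^{-A}$, then (F1) gives
$|Df(z_1)X(z_1)+\tau'|\leq d^{10-A}$. So $p_1(z_1)$ lies in a known disc
of radius $d^{14-A}$. We apply Lemma \ref{cond}(b) at $z_1$, with the
points $z_0,z_2,\dots,z_N$ each listed twice. For $j\geq2$, the
inequality $\varrho(z_1,z_j)<1$ can hold only at old times, and then
$\varrho(z_1,z_j)\geq s_j$. Thus $s\geq d^{-2\beta(L+1)}$, and the
probability is at most $Kd^{-12}$. \qed

\section{Expansion away from the critical set}
In this section and the next, $f$ is a fixed admissible map.

\subsection{Constants}
With $A$ and $M$ from Proposition \ref{initial}, put in this order
\begin{gather*}
H=H_0^{M+1},\qquad \lambda=\frac{\theta}{5H},\qquad
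\alpha=\frac{\lambda}{32H},\qquad A_1=A(H+1),\\
\kappa=2A_1+2A+7,\qquad \gamma=A+1+\frac{10(\kappa+1)}\alpha,\qquad
N=\Bigl\lceil\frac{4\gamma(H+1)}\lambda\Bigr\rceil,
\end{gather*}
and $\delta=d^{-\gamma}$. Note that $N\geq\gamma\geq A+\kappa+2$ and
$\alpha N\geq50$.

\subsection{Shrinking of pull-backs}
For $r\leq r_0$, let $V_m(z,r)$ be the component of
$f^{-m}(B(f^m(z),r))$ containing $z$. A proper holomorphic map between
simply connected domains pulls simply connected subdomains back to simply
connected ones. So (F2) and induction show that, for all $m\geq1$, the
set $V_m(z,r)$ is simply connected and has diameter at most $r_1$. In
particular Koebe's theorems apply to univalent pull-backs in the
spherical metric, with absolute constants.

\begin{lemma}\label{shrink}
For all $z$, $1\leq m\leq N$ and $0<\eta\leq1$ we have
\[
\diam V_m(z,r_0)\leq d^{-4\lambda m},\qquad
\diam V_m(z,\eta r_0)\leq K\eta^{1/H}d^{-4\lambda m}.
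\]
\end{lemma}

\begin{proof}
Consider the sets $V_{m-j}(f^j(z),r_0)$ for $0\leq j<m$. On each of them
$f$ has degree at most $H_0$, and it has degree one if the set contains
no critical point. Suppose that the first set to meet $\Cr$ has index $j$
and contains $c\in\Cr$. If a later set, of index $i$, meets $\Cr$, then
$\dist(f^{i-j}(c),\Cr)\leq r_1$. By (F3) this happens at most $M$ times.
So $f^m$ has degree at most $H$ on $V=V_m(z,r_0)$.

In rotated affine coordinates, $f^m|_V$ is a constant multiple of a
proper map $h$ from $V$ to the unit disc. Let $y_i$ be its zeros. The
maximum principle, applied to $h(y)^{-1}\prod_i(y-y_i)$, gives
$|h(y)|\geq\prod_i(|y-y_i|/\diam V)$. So $V_m(z,\eta r_0)$ is a connected
set covered by at most $H$ discs of radius $K\eta^{1/H}\diam V$. Hence
\[
\diam V_m(z,\eta r_0)\leq K\eta^{1/H}\diam V_m(z,r_0).
\]
By (F2), $V_{m+1}(z,r_0)\subset V_m(z,r_1)$. Taking $\eta=d^{-\theta}$
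and using $Kd^{-\theta/H}\leq d^{-4\lambda}$, we obtain the first
inequality by induction on $m$. The second follows.
\end{proof}

\begin{cor}\label{outside}
Let $\delta^2\leq\eta\leq d^{-1}$ and $m\geq0$. If
$\dist(f^j(z),\Cr)\geq\eta$ for $0\leq j<m$, then
$|Df^m(z)|\geq\eta^{H+1}d^{3\lambda m}$.
\end{cor}

\begin{proof}
Let $1\leq m\leq N$ and $r=\eta^Hr_0$. By Lemma \ref{shrink}, the sets
$V_{m-j}(f^j(z),r)$ with $j<m$ have diameter less than $\eta$, so they
miss $\Cr$. Thus $f^m$ is univalent on $V_m(z,r)$. The Schwarz lemma
gives
\[
|Df^m(z)|\geq K^{-1}r\,d^{4\lambda m}\geq\eta^{H+1}d^{4\lambda m}.
\]
For $m=N$ the right side is at least $d^{3\lambda N}$. In general, split
the orbit into blocks of length $N$ and one shorter block.
\end{proof}

\section{Restoring the inductive assumption}
Define the {\it depth} of the orbit of $c\in\Cr$ at time $j\geq1$ by
\[
\ell_j=\ell_j(c)=\max\Bigl\{0,\ \log_d\frac{\delta}{\dist(z_j,\Cr)}\Bigr\}.
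\]
A time of positive depth is called a {\it return}. The inductive
assumption is
\begin{equation*}\tag*{$(W)_n$}
\sum_{j=1}^k\ell_j(c)\leq\alpha k\quad
\text{for all $k\leq n$ and $c\in\Cr$.}
\end{equation*}
By (F3) there are no returns up to time $N$, so $(W)_N$ holds.

\subsection{Growth and transversality}
\begin{prop}\label{growth}
Assume $(W)_n$ with $n\geq N$. For every $c\in\Cr$:
\begin{itemize}
\item[(a)] $|Df^k(z_1)|\geq d^{\lambda k-A_1}$ for $0\leq k\leq n$;
\item[(b)] $|Df^k(z_1)|\geq d^{\lambda k}$ for $N\leq k\leq n$;
\item[(c)] $|\tau_k|\geq d^{-A}/2$ for $N\leq k\leq n+1$.
\end{itemize}
\end{prop}

\begin{proof}
For $k\leq N$, (a) follows from (F3) and Corollary \ref{outside} with
$\eta=d^{-A}$. For larger $k$ it follows from (b).

To prove (b), remove from $[1,k]$ the times at which
$\dist(z_j,\Cr)<\delta^2$. Apply Corollary \ref{outside} with
$\eta=\delta^2$ to the remaining intervals. At a removed time we have
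$\ell_j>\gamma$, and $|Df(z_j)|\geq d^{-20-\gamma-\ell_j}$ by (F1).
Summing over the removed times,
\begin{align*}
\log_d|Df^k(z_1)|&\geq3\lambda k-2\gamma(H+1)
-\sum_j\bigl(3\lambda+2\gamma(H+1)+20+\gamma+\ell_j\bigr)\\
&\geq3\lambda k-2\gamma(H+1)-(2H+5)\alpha k\geq\lambda k .
\end{align*}
By (b), $|\tau_k-\tau_N|\leq2d^{-\lambda N}$. Together with (F4), this
gives (c).
\end{proof}

\subsection{Essential returns}
Let $n>N$ and assume $(W)_{n-1}$. Fix $c\in\Cr$ with $z_n\notin\Cr$. For
a return $\nu\leq n$ put
\[
\omega_\nu=d^{\kappa+\ell_\nu/2}\dist(z_\nu,\Cr)
=d^{\kappa-\gamma-\ell_\nu/2}\leq d^{-A-2}.
\]
We call $\nu$ {\it essential} if $f^{\nu-1}$ is univalent on
$V_{\nu-1}(z_1,\omega_\nu)$.

\begin{prop}\label{half}
The sum of $\ell_\nu$ over the essential returns $\nu\leq n$ is at least
$\frac12\sum_{j=1}^n\ell_j$.
\end{prop}

\begin{proof}
We first show that any two returns are at least $(\kappa+1)/\alpha$
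apart. Let $j$ and $j+i$ be returns with $1\leq i\leq N$, and let
$c'\in\Cr$ be within $\delta$ of $z_j$. By (F3) and (F1),
\[
d^{-A}\leq\dist(f^i(c'),\Cr)\leq\delta+2d^{10i}\delta .
\]
So $10i\geq\gamma-A-1$, as required. For $i>N$ there is nothing to prove.

Let $\nu$ be an inessential return, and write $\omega=\omega_\nu$ and
$\omega^{(k)}=(1+\frac1{k+1})\omega$. There is a least $k\in[1,\nu-1]$
such that $V=V_k(z_{\nu-k},\omega^{(k)})$ contains a critical point $c'$.
Put $j=\nu-k$. We say that $\nu$ is {\it attached} to $j$.

Since $f^k(c')\in B(z_\nu,2\omega)$, we have
$\dist(f^k(c'),\Cr)\leq3\omega$. By (F3) this forces $k>N$. It also gives
\begin{equation}\label{copy}
\ell_\nu(c)\leq2\ell_k(c')+2(\kappa+1).
\end{equation}
By the minimality of $k$, the map $f^{k-1}$ is univalent on
$V_{k-1}(z_{j+1},\omega^{(k-1)})$. As
$\omega^{(k)}/\omega^{(k-1)}=1-(k+1)^{-2}$, Koebe's theorem bounds its
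distortion on $f(V)$ by $Kk^8$. The set $f(V)$ contains $f(c')$. So
Proposition \ref{growth}(b), applied to $c'$, gives
\[
\diam f(V)\leq Kk^8\omega\,d^{-\lambda(k-1)}\leq d^{-\lambda k/2}r_0 .
\]
By Lemma \ref{shrink} with $m=1$, we get
$\sigma(z_j,c')\leq d^{-\lambda k/(2H)}$. Since $k>N$,
\begin{equation}\label{deep}
\ell_j(c)\geq\frac{\lambda k}{2H}-\gamma\geq\frac{\lambda k}{4H}.
\end{equation}
Moreover $c'$ lies within $\delta$ of $z_j$, so by (F1) it is determined
by $j$.

Fix $j$, and let $j+k_j$ be the last return attached to it. Then
$k_j\leq n-1$, and at most $\alpha k_j/(\kappa+1)$ returns are attached
to $j$. Sum \eqref{copy} over them, and use $(W)_{n-1}$ for $c'$ and then
\eqref{deep}. Their total depth is at most
\[
2\alpha k_j+2\alpha k_j\leq\frac{16H\alpha}\lambda\,\ell_j(c)
=\frac{\ell_j(c)}2 .
\]
Summing over $j$ proves the proposition.
\end{proof}

\section{Parameter exclusion: the remaining steps}
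Fix any rational map $f_0$ of degree $d$, and consider the line
$f_t=f_0+t$. For $n>N$, let $E_n$ be the set of $t$ with $|t|\leq d$ such
that $f_t$ is admissible and satisfies $(W)_{n-1}$ but not $(W)_n$. We
write $|\cdot|$ for planar outer measure.

\begin{prop}\label{measure}
We have $\sum_{n>N}|E_n|\leq d^{-6}$.
\end{prop}

\subsection{Expansion in parameter space}
Let $t_0\in E_n$, $f=f_{t_0}$ and $c\in\Cr$, with $z_n\notin\Cr$. For an
essential return $\nu\leq n$ put
\[
\Delta_\nu=|Df^{\nu-1}(z_1)|,\qquad
R_\nu(t_0)=d^{-2A_1-A-3}\,\omega_\nu/\Delta_\nu\leq1 .
\]

\begin{lemma}\label{param}
Let $m=\lceil\ell_\nu\rceil$ and $\eta=d^{-1-m/2}$.
\begin{itemize}
\item[(a)] If $|t-t_0|<R_\nu(t_0)$ and the $f_t$-orbit of $c$ has depth
greater than $m-1$ at time $\nu$, then $|t-t_0|<\eta R_\nu(t_0)$.
\item[(b)] If $\nu'\in(\nu,n]$ is an essential return, then
$R_{\nu'}(t_0)\leq\eta R_\nu(t_0)$.
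\end{itemize}
\end{lemma}

\begin{proof}
Translate the parameter so that $t_0=0$. Write $\omega,\Delta,R$ for
$\omega_\nu,\Delta_\nu,R_\nu(0)$, and put $e=\dist(z_\nu,\Cr)$. For
$1\leq i\leq\nu$, let $h_i$ be the inverse branch of $f^{\nu-i}$ on
$B(z_\nu,\omega)$ which sends $z_\nu$ to $z_i$. By Proposition
\ref{growth}(a),
\[
|Dh_i(z_\nu)|=|Df^{i-1}(z_1)|/\Delta\geq d^{\lambda(i-1)-A_1}/\Delta .
\]

Let $|t|<R^*=d^{-A_1-1}\omega/\Delta$ and put $y_0=z_\nu$. We construct
points $y_i\in B(z_\nu,\omega/2)$ such that
\[
f_t^i(c)=h_i(y_i),\qquad
\sigma(y_i,y_{i-1})\leq K\omega\,d^{-1-\lambda(i-1)} .
\]
Given $y_{i-1}$, we have $f_t^i(c)=h_i(y_{i-1})+t$. This point lies
within $|t|$ of $h_i(y_{i-1})$. Koebe's theorems then provide $y_i$ with
the stated bound. These bounds sum to less than $\omega/4$, so the
construction continues up to $i=\nu$.

Let $\zeta(t)$ be the point $f_t^\nu(c)=y_\nu$ in a rotated affine
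coordinate centered at $z_\nu$. Then $\zeta(0)=0$, and
$|\zeta|\leq\omega$ on $|t|<R^*$. By \eqref{tau} and Proposition
\ref{growth}(c), $|\zeta'(0)|\geq d^{-A}\Delta/2$. For $|t|<R$, Cauchy's
estimates give
\[
|\zeta(t)-\zeta'(0)t|\leq2\omega|t/R^*|^2\leq2d^{-A-1}\Delta|t| .
\]
Hence $|\zeta(t)|\geq d^{-A}\Delta|t|/4$.

In (a), the point $f_t^\nu(c)$ lies within $d\cdot e$ of a critical
point. By (F1), $B(z_\nu,2\omega)$ contains only one critical point, so
$|\zeta(t)|\leq Kd\cdot e$. Therefore
\[
|t|/R\leq Kd^{2A_1+2A+4}\,e/\omega=Kd^{-3-\ell_\nu/2}<\eta .
\]

In (b), the set $V_{\nu'-\nu}(z_\nu,\omega_{\nu'})$ is a univalent
pull-back and contains no critical point. By Koebe's one-quarter theorem,
$\omega_{\nu'}\Delta/\Delta_{\nu'}\leq Ke$. Thus
$R_{\nu'}(0)/R\leq Ke/\omega\leq\eta$.
\end{proof}

\subsection{A hierarchy of coverings}
Let $t\in E_n$. By Proposition \ref{growth}, the maps $t\mapsto f_t^n(c)$
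are non-constant. So $f_t^n(\Cr)$ meets $\Cr$ for only finitely many $t$,
which we discard. For any other $t\in E_n$, some $c\in\Cr$ satisfies
$\sum_{j\leq n}\ell_j(c)>\alpha n$. By Proposition \ref{half}, $t$
belongs to a set $E(c,\mathcal X)$, where
\[
\mathcal X=((\nu_1,m_1),\dots,(\nu_q,m_q)),\quad
\nu_1<\dots<\nu_q\leq n,\quad m_i\geq1,\quad\sum_im_i\geq\frac{\alpha n}2 .
\]
Here $E(c,\mathcal X)$ consists of the remaining parameters in $E_n$ for
which the essential returns of $c$ up to time $n$ are the $\nu_i$, with
$\lceil\ell_{\nu_i}\rceil=m_i$.

\begin{lemma}\label{cover}
We have $|E(c,\mathcal X)|\leq4d^2\prod_{i=1}^qd^{-1-m_i}$.
\end{lemma}

\begin{proof}
Write $E=E(c,\mathcal X)$, $\eta_i=d^{-1-m_i/2}$, and $\mathbb D(t,r)$
for a Euclidean disc. Put
\[
U_i=\bigcup_{t\in E}\mathbb D(t,R_{\nu_i}(t)),\qquad
U_i'=\bigcup_{t\in E}\mathbb D(t,\eta_iR_{\nu_i}(t)).
\]
Then $E\subset U_q'$ and $|U_1|\leq4d^2$. By Lemma \ref{param}(b),
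$U_{i+1}\subset U_i'$.

Fix $i$ and write $R=R_{\nu_i}$. Vitali's covering lemma gives disjoint
discs $\mathbb D(t_k,R(t_k)/5)$, with $t_k\in E$, such that for every
$t\in E$ the disc $\mathbb D(t,R(t)/5)$ meets one of them with
$R(t)\leq2R(t_k)$. Then $|t-t_k|<R(t_k)$, and Lemma \ref{param}(a)
improves this to $|t-t_k|<\eta_iR(t_k)$. So the discs
$\mathbb D(t_k,3\eta_iR(t_k))$ cover $U_i'$. It follows that
\[
|U_i'|\leq225\,\eta_i^2|U_i|\leq d^{-1-m_i}|U_i| .
\]
Multiplying these inequalities proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{measure}]
Since $\sum m_i\geq\alpha n/2$,
\[
\sum_{\mathcal X}\prod_id^{-1-m_i}\leq
d^{-\alpha n/4}\Bigl(1+\sum_{m\geq1}d^{-1-m/2}\Bigr)^n\leq d^{-\alpha n/5}.
\]
There are fewer than $2d$ critical points, so
$|E_n|\leq8d^{3-\alpha n/5}$. Now sum over $n>N$ and use
$\alpha N\geq50$.
\end{proof}

\subsection{Conclusion}
Use the Hermitian product for which the monomials $\binom dk^{1/2}z^k$
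are orthonormal, and write $P=P_0+tQ$ with $P_0$ orthogonal to $Q$. Then
$f=P_0/Q+t$. Given $P_0$ and $Q$, the parameter $t$ is Gaussian with
variance $\|Q\|^{-2}$, so its density is at most $\|Q\|^2$. We have
$\Ex\|Q\|^2=d+1$ and $\Ex\|Q\|^{-2}=1/d$. By Proposition \ref{measure},
the probability that $f$ is admissible but violates some $(W)_n$ is at
most
\[
\Pb(|t|>d)+(d+1)d^{-6}\leq2d^{-3}.
\]
Together with Propositions \ref{initial} and \ref{growth}(a), this shows
that \eqref{CE} holds with probability at least $1-d^{-1+3\varepsilon}$.

Suppose that \eqref{CE} holds. Then no critical value lies in the Fatou
set, since the derivatives of the iterates are bounded at each point of
that set. Every attracting or parabolic basin contains a critical point,
so there are no such basins. By \cite[Theorem 1]{GS}, a Collet--Eckmann
map has no Siegel discs and no Herman rings. By Sullivan's theorem
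\cite{Su} and the classification of periodic Fatou components, the Fatou
set is empty. As $\varepsilon$ was arbitrary, the first assertion of the
Main Theorem is proved. \qed

\section{Attracting fixed points}
Put $r=1/(32\Lambda d)$. Let $\mathcal E_z$ be the event that, at the
point $z$,
\[
\sigma(f(z),z)\leq r/4,\qquad|p_1|\leq d^{-1/2}/20,\qquad
|a_0|\geq1,\qquad|p_2|\geq1 .
\]
These four conditions are independent, so
$K^{-1}r^2/d\leq\Pb(\mathcal E_z)\leq Kr^2/d$.

On $\G\cap\mathcal E_z$, for $|u|\leq2\sqrt d\,r$ we have
\[
|p/q|\leq2(|p_1||u|+\Lambda|u|^2)\leq r/5+r/4 .
\]
So $f$ maps $B(z,r)$ into $B(z,3r/4)$. By the Schwarz lemma it has an
attracting fixed point. It thus suffices to bound $\Pb(S>0)$ from below,
where
\[
S=1_\G\cdot\area\{z\colon\mathcal E_z\text{ holds}\}.
\]
By \eqref{G} we have $d^{-3}\lesssim\Ex S$.

Suppose that $\G$, $\mathcal E_z$ and $\mathcal E_{z'}$ hold, and let $u$
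be the scaled coordinate of $z'$ at $z$. If $|u|\leq\Lambda^{-3}$, then
$|a_0\wedge a_2|\geq1$ at $z$ gives
\[
|u|-\Lambda d^{-1/2}\leq|w_z(u)|\leq2|w_{z'}(0)|\leq2\Lambda d^{-1/2}.
\]
So either $\sigma(z,z')\lesssim d^{-1}$ or
$\varrho(z,z')\geq\Lambda^{-3}/2$.

Pairs of the first kind contribute $\lesssim d^{-3}\cdot d^{-2}$ to
$\Ex S^2$. For a pair of the second kind, condition on $a_0(z)$ and
$a_1(z)$, and apply Lemma \ref{cond}(a) and (b) at $z'$. This gives
$\Pb(\G\cap\mathcal E_z\cap\mathcal E_{z'})\lesssim d^{-6}$. Hence
$\Ex S^2\lesssim d^{-5}$, and
\[
\Pb(S>0)\geq\frac{(\Ex S)^2}{\Ex S^2}\geq d^{-1}(\log d)^{-K}.
\]
No constant in this section depends on $\varepsilon$. This completes the
proof of the Main Theorem. \qed

\begin{thebibliography}{99}

\bibitem{An} M. Ancona, {\it Critical points of random branched coverings
of the Riemann sphere}, arXiv:1905.04043.

\bibitem{As1} M. Aspenberg, {\it The Collet--Eckmann condition for
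rational functions on the Riemann sphere}, Math. Z. {\bf 273} (2013),
935--980.

\bibitem{As2} M. Aspenberg, {\it Slowly recurrent Collet--Eckmann maps on
the Riemann sphere}, arXiv:2103.14432.

\bibitem{AGMV} M. Astorg, T. Gauthier, N. Mihalache and G. Vigny, {\it
Collet, Eckmann and the bifurcation measure}, Invent. Math. {\bf 217}
(2019), 749--797.

\bibitem{AW} J.-M. Aza\"is and M. Wschebor, {\it Level sets and extrema
of random processes and fields}, Wiley, 2009.

\bibitem{BC} M. Benedicks and L. Carleson, {\it The dynamics of the
H\'enon map}, Ann. of Math. {\bf 133} (1991), 73--169.

\bibitem{GS} J. Graczyk and S. Smirnov, {\it Collet, Eckmann and
H\"older}, Invent. Math. {\bf 133} (1998), 69--96.

\bibitem{Ja} M. Jakobson, {\it Absolutely continuous invariant measures
for one-parameter families of one-dimensional maps}, Comm. Math. Phys.
{\bf 81} (1981), 39--88.

\bibitem{Mc} C. McMullen, {\it Frontiers in complex dynamics}, Bull.
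Amer. Math. Soc. {\bf 31} (1994), 155--172.

\bibitem{Pr} F. Przytycki, {\it Iterations of holomorphic Collet--Eckmann
maps: conformal and invariant measures}, Trans. Amer. Math. Soc. {\bf
350} (1998), 717--742.

\bibitem{PRL} F. Przytycki and J. Rivera-Letelier, {\it Statistical
properties of topological Collet--Eckmann maps}, Ann. Sci. \'Ecole Norm.
Sup. {\bf 40} (2007), 135--178.

\bibitem{PR} F. Przytycki and S. Rohde, {\it Porosity of Collet--Eckmann
Julia sets}, Fund. Math. {\bf 155} (1998), 189--199.

\bibitem{Re} M. Rees, {\it Positive measure sets of ergodic rational
maps}, Ann. Sci. \'Ecole Norm. Sup. {\bf 19} (1986), 383--407.

\bibitem{Su} D. Sullivan, {\it Quasiconformal homeomorphisms and dynamics
I}, Ann. of Math. {\bf 122} (1985), 401--418.

\bibitem{Ta} H. Takahasi, {\it Asymptotic likelihood of chaos for smooth
families of circle maps}, arXiv preprint, August 2009.

\bibitem{Ts} M. Tsujii, {\it Positive Lyapunov exponents in families of
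one dimensional dynamical systems}, Invent. Math. {\bf 111} (1993),
113--137.

\end{thebibliography}
\end{document}
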